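\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}
\newcommand{\bH}{\mathbb H^3}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\be}{\mathbf e}
\newcommand{\e}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Curv}{Curv}
\DeclareMathOperator{\vol}{vol}

\title[Sharp error terms for circles]{Sharp error terms in the equidistribution of circles for Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

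\begin{document}

\begin{abstract}
Let $\cP$ be a locally finite circle packing made of finitely many orbits of a geometrically finite group with critical exponent $\delta>1$. We count the circles of curvature less than $T$ which meet a bounded set with rectifiable boundary. The count is a finite sum of powers of $T$, given by the small Laplace eigenvalues, with error $O(T^{\max\{1,3\delta/4\}+\e})$. For every Apollonian packing this gives $cT^\delta+O(T^{1+\e})$, and the exponent $1$ cannot be lowered for this class of sets. The best previous exponent was $(\delta+1)/2$, for the total count in a bounded Kleinian packing.
\end{abstract}

\maketitle

\section{Introduction}

As in \cite{OS}, a circle packing will mean any countable family $\cP$ of circles and lines in $\mathbb C$, which may cross each other. It is locally finite if each bounded set meets only finitely many members of curvature below any given bound. For a bounded set $E\subset\mathbb C$ we study
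\[
N_T(\cP,E):=\#\{C\in\cP: C\cap E\neq\emptyset,\ \Curv(C)<T\}.
\]

Suppose that $\cP$ is a finite union of orbits of a geometrically finite group $\Gamma$ with critical exponent $\delta>1$. Let $\omega_\Gamma$ be the Patterson--Sullivan measure on $\mathbb C$ seen from $\infty$. Oh and Shah \cite{OS} proved that there is $c=c(\Gamma,\cP)>0$ such that $N_T(\cP,E)/T^\delta\to c\,\omega_\Gamma(E)$ whenever $\omega_\Gamma(\partial E)=0$. Pan \cite[Theorem 1.1]{Pan} obtained an error $O(T^{\delta-\eta})$, with some $\eta>0$, for connected sets which are \emph{regular}: the $r$-neighborhood of $\partial E$ has measure $O(r^p)$ for some $p>0$.

Stronger bounds are known for the total count in a bounded Kleinian packing, where the circles bound the components of the domain of discontinuity. The Apollonian asymptotic of Kontorovich--Oh \cite{KO} was made effective in \cite{LO,Vi}. The error exponent $(3\delta+2)/5$ follows in that case from Kontorovich--Lutsko \cite{KL} and Kelmer--Kontorovich--Lutsko \cite{KKL}. Recently Edwards \cite{Ed} reached the Lax--Phillips exponent $(\delta+1)/2$ for all bounded Kleinian packings, and $(\delta+2)/3$ in mean square. The exponent $1$, which corresponds to the bottom of the continuous spectrum, was known for smoothed counts \cite{KL}. We reach it for the sharp count when $\delta\le 4/3$, and we improve on $(\delta+1)/2$ for all $1<\delta<2$.

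Write the eigenvalues in $[0,1)$ of the Laplacian on $\Gamma\backslash\bH$ as $s_j(2-s_j)$, with $\delta=s_0>s_1>\dots>1$.

\begin{thm}\label{main}
Let $\Gamma<\operatorname{Isom}(\bH)$ be a non-elementary geometrically finite discrete group with $\delta>1$. Let $\cP\ne\emptyset$ be a locally finite circle packing which is a finite union of $\Gamma$-orbits. Let $E\subset\mathbb C$ be a bounded Borel set, let $1\le q<\delta$, and assume one of the following:
\begin{enumerate}
\item[(a)] $\partial E$ has upper box dimension at most $q$;
\item[(b)] the $r$-neighborhood of $\partial E$ has $\omega_\Gamma$-measure $O(r^{\delta-q})$ as $r\to0$.
\end{enumerate}
Put $\theta=\max\{q,3\delta/4\}$. There are constants $c_j(E)$ such that for every $\e>0$, as $T\to\infty$,
\[
N_T(\cP,E)=c\,\omega_\Gamma(E)\,T^\delta+\sum_{j\ge1,\ s_j>\theta}c_j(E)\,T^{s_j}+O(T^{\theta+\e}).
\]
In particular, if $\partial E$ is a finite union of rectifiable curves, the error is $O(T^{\max\{1,3\delta/4\}+\e})$.
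\end{thm}

Every regular set satisfies (b) with $q=\max\{1,\delta-p\}$. So for $\delta>1$ Pan's theorem holds without connectedness and with any
\[
\eta<\min\{p,\ \delta-1,\ \delta/4,\ \delta-s_1\},
\]
the last entry being omitted if there is no $s_1$. Cusps of either rank and infinite bouquets of tangent circles are allowed.

\subsection*{Apollonian circle packings}
Here $\delta=1.3056\ldots<4/3$.

\begin{cor}\label{apol}
Let $\cP$ be any Apollonian circle packing, and let $E$ be a bounded Borel set whose boundary is a finite union of rectifiable curves. Then
\[
N_T(\cP,E)=c\,\omega_\Gamma(E)\,T^\delta+O(T^{1+\e})\qquad\text{for every }\e>0.
\]
In particular, a bounded Apollonian packing has $c_{\cP}T^\delta+O(T^{1+\e})$ circles of curvature less than $T$.

The exponent $1$ is optimal in the first statement. For each $\cP$ there is a connected $E$, with a circle as boundary, such that $\omega_\Gamma(E)=0$ and $\liminf N_T(\cP,E)/T=0<\limsup N_T(\cP,E)/T$.
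\end{cor}

The exponent of \cite{Ed} in this case is $1.1528\ldots$.

We claim no lower bound for the error in the total count. We do not know whether the exponent $1$ holds for $4/3<\delta\le2$. At $\delta=2$ our bound is the classical $3/2$; for related problems on lattices, square-root cancellation is known for almost every base point \cite{CD,Vo}. The range $\delta\le 1$ is not treated here.

\subsection*{On the proof of Theorem \ref{main}}
We write the Dirichlet series of the curvatures as the pairing of two waves on $\Gamma\backslash\bH$, one emitted by a horosphere and one by a plane. Bounding this pairing by the spectral theorem is the method of \cite{Ed}, and gives $(\delta+1)/2$.

We first let each wave travel, and discard the part which has left the convex core. The energy that remains at frequency $\lambda$ is controlled by the number of collisions between different sheets of the wave front. Two sheets collide along a curve. This lets us count collisions at a coarser scale, where they are in turn controlled by the energy at frequencies up to about $\lambda^{1/2}$. The resulting recursion is the main new ingredient.

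Localization near the limit set is familiar from work on resonances, such as \cite{DZ}. Averaging over the frequency and counting coincidences of phases is the principle of the double large sieve \cite{BI}; Soares \cite{So} uses such an average for Schottky surfaces.

\section{Preliminaries}

\subsection{Notations}
Let $G=\operatorname{Isom}(\bH)$ and $M=\Gamma\backslash\bH$, and let $\|\cdot\|$ be the norm of $L^2(M)$. We use the upper half-space, with points $x=(z,y)$ and $o=(0,1)$. We also use the hyperboloid $\ip xx=1$ in $\mathbb R^{1,3}$, where $\cosh d(x,x')=\ip x{x'}$.

A point $\xi\in\partial\bH$ is represented by the null vector with $\ip\xi o=1$. A function on $\partial\bH$ is evaluated at a null vector through its direction. On $\partial\bH$, $\dist$ and $|\cdot|$ denote the visual metric and measure from $o$. The vector $\be$ represents $\infty$, so $\ip x\be=1/y$. If $\ip vv=-4\kappa\le0$ and $c=\ip\be v>0$, there is $z_v\in\mathbb C$ with
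\begin{equation}\label{coord}
\ip xv=\frac c{2y}\Big(|z-z_v|^2+y^2-\frac{4\kappa}{c^2}\Big).
\end{equation}
The plane $\hat C$ spanned by a circle $C$ is $\{\ip x{n_C}=0\}$, where $\ip{n_C}{n_C}=-1$, and $\Curv(C)=|\ip\be{n_C}|$.

Put $L_s=\Delta+s(2-s)$, $s=\sigma+it$. By \cite{LP}, the spectrum of $-\Delta$ on $M$ below $1$ consists of finitely many eigenvalues. Hence $L_s^{-1}$ is meromorphic for $\sigma>1$, with simple poles at the $s_j$. Self-adjointness gives
\begin{equation}\label{res}
\|L_s^{-1}\|\le \big(2(\sigma-1)|t|\big)^{-1}.
\end{equation}
Throughout, $\e>0$ is small, with $1+\e<s_j$ for all $j$, and
\[
\beta_0:=\max\{0,3\delta-4\}.
\]
Implied constants may depend on $\Gamma$ and $\e$, except that $O(\e)$ in an exponent has an absolute constant.

\subsection{The convex hull and the Patterson--Sullivan density}
Let $\Lambda$ be the limit set, and $\cH_R$ the closed $R$-neighborhood of its convex hull. We use the following standard facts \cite{Bow,Su1,Su2}.

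\begin{enumerate}
\item[(G1)] Let $x\in\cH_R$. If the ray from $x$ to $\xi$ is in $\cH_R$ at time $u$, then $\xi$ is within $O_R(e^{-u})$ of $\Lambda$ as seen from $x$. The converse holds with a larger $R$.
\item[(G2)] There is a $\Gamma$-invariant, locally finite family of disjoint open horoballs $H_p$, based at the parabolic points, such that $\Gamma$ acts cocompactly on $\cH_R\setminus\bigcup H_p$ for all $R$. They may be shrunk at will.
\item[(G3)] Let $\{\nu_x\}$ be the Patterson--Sullivan density and $\phi_0(x)$ the total mass of $\nu_x$. By the shadow lemma, $\#\{\gamma:d(x,\gamma o)\le\rho\}\ll e^{\delta\rho}\phi_0(x)$.
\item[(G4)] At depth between $\log Y$ and $\log 2Y$ in a cusp of rank $k\le2$, we have $\phi_0\ll Y^{k-\delta}$, and this part of $\Gamma\backslash\cH_R$ has volume $O_R(Y^{-k})$.
\end{enumerate}

For $Z\ge2$ set
\begin{align*}
\cG_R(Z)&=\{g\in G: go\in\cH_R,\ g(0,Z)\in\cH_R\},\\
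n_R(g)&=\#\{\gamma\in\Gamma:d(go,\gamma o)\le\log Z+R\}.
\end{align*}

\begin{lem}\label{area}
We have $|\{\xi:\dist(\xi,\Lambda)\le R/Z\}|\ll_R Z^{\delta-2}$, and
\[
\int_{\Gamma\backslash\cG_R(Z)}n_{R'}(g)^2\,dg\ll_{R,R'} Z^{2+\beta_0}\log Z.
\]
\end{lem}

\begin{proof}
Let $x\in\cH_R$ have depth $\log Y$, with $Y=1$ outside the horoballs. Let $A(x)$ be the visual measure of the rays from $x$ which are in $\cH_R$ at time $\log Z$.

The rays which are then outside all horoballs contribute $O(Z^{\delta-2}\phi_0(x))$, by (G2) and (G3). A horoball at signed distance $\rho\le\log Z$ from $x$ contributes $O(e^{-\rho}/Z)$. If $\rho\ge0$, its point nearest to $x$ lies within $O(1)$ of $\Gamma o$. So there are $O(e^{\delta m}\phi_0(x))$ horoballs with $\rho\in[m,m+1]$, $m\geq0$. Since $\delta>1$, summing gives
\[
A(x)\ll Z^{\delta-2}\phi_0(x)+Y/Z.
\]
Taking $x=o$ proves the first claim.

By (G4) we get $A(x)\ll\min\{1,(Y/Z)^{2-\delta}\}$. By (G3) and (G4) the integral is therefore
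\[
\ll Z^{2\delta}\int_{\Gamma\backslash\cH_R}\phi_0^2A
\ll Z^{2\delta}\sum_{Y=1,2,4,\dots}Y^{2-2\delta}\min\{1,(Y/Z)^{2-\delta}\},
\]
which is $O((Z^{3\delta-2}+Z^2)\log Z)$.
\end{proof}

\subsection{Oscillatory integrals}
Let $S\ge1$. Suppose that on the compact support of $A$ we have $|\nabla^jA|\ll S^j$, $|\nabla\Phi|\ge\mu$, and $|\nabla^j\Phi|\ll S^{j-1}|\nabla\Phi|$ for $j\ge2$. Integration by parts along $\nabla\Phi/|\nabla\Phi|^2$ gives
\begin{equation}\label{NS}
\int Ae^{it\Phi}\ll_N\vol(\supp A)\,\big(S/(|t|\mu)\big)^N.
\end{equation}

\begin{lem}\label{test}
Fix $A\in C_c^\infty(\bH)$ and put $k_t=A\,y^{it}$. For $t\ge1$ and $W\in L^2(M)$,
\[
\int_{\Gamma\backslash G}\Big|\int_{\bH}W(gx)k_t(x)\,dx\Big|^2dg\ll t^{-2}\|W\|^2.
\]
\end{lem}

\begin{proof}
For $r,r'\in\operatorname{Stab}_G(o)$, (\ref{NS}) bounds the inner product of $k_t\circ r^{-1}$ and $k_t\circ r'^{-1}$ by $O((1+t\dist(r\infty,r'\infty))^{-3})$. By Schur's test, the average of the integrand over $g\operatorname{Stab}_G(o)$ is $\ll t^{-2}\int_{B(go,R)}|W|^2$, for a fixed $R$. Now integrate over $go\in M$.
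\end{proof}

\section{Mean square estimates for beams}

\subsection{Beams}
\begin{defn}
A \emph{datum} is a pair $(v,f)$ such that $\ip vv=-4\kappa\le0$, the entries of $v$ are at most $R$ in absolute value, and $f\ge0$ is a smooth function on $\partial\bH$ supported in
\[
\cK_R=\{\xi:\ip\xi v\ge1/R\}\neq\emptyset.
\]
Implied constants may depend on $R$ and on bounds for the derivatives of $f$, but not otherwise on the datum.
\end{defn}

Define $u=u(x)$ by $\ip xv=e^u-\kappa e^{-u}$, and put $J=e^u+\kappa e^{-u}$. Up to an additive constant, $u$ is a Busemann function if $\kappa=0$, and the signed distance from a plane if $\kappa>0$. Its gradient lines are geodesics. The one through $x$ ends at the direction $\xi(x)$ of the null vector $\eta(x)=x+\nabla u$. Differentiating the definition of $u$ gives
\begin{equation}\label{eta}
v=2e^ux-J\eta(x),\qquad \ip{\eta(x)}v=2e^u.
\end{equation}
Thus $x=J\xi/\ip\xi v+e^{-u}v/2$ with $\xi=\xi(x)$. If $\xi\in\cK_R$ and $u\ge0$, this point is within $O(1)$ of the point at time $u$ on the ray from $o$ to $\xi$.

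In the coordinates $(u,\xi)$ the metric is $du^2+J^2\ip\xi v^{-2}|d\xi|^2$. Let $\Delta_v$ be the Laplacian of $\ip\xi v^{-2}|d\xi|^2$, and put $\mathcal D=\partial_u^2+J^{-2}\Delta_v$. Since $J''=J$,
\begin{equation}\label{Ls}
L_s\big(a\,e^{-(s-1)u}/J\big)=\big(\mathcal Da-2(s-1)\partial_ua\big)\,e^{-(s-1)u}/J.
\end{equation}

Fix a smooth $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$, and an integer $K\ge0$. The \emph{beam} with profile $f$ and starting time $\tau\ge0$ is the usual WKB approximation
\begin{gather*}
b=\chi(u-\tau)\,a\,e^{-(s-1)u}/J,\qquad a=\sum_{k=0}^K(2s-2)^{-k}a_k,\\
a_0=f(\xi),\qquad a_{k+1}=-\int_u^\infty\mathcal Da_k\,du'.
\end{gather*}
By (\ref{Ls}), $L_sb=b^\sharp+b^\flat$, where
\begin{align*}
b^\sharp&=\big(\chi''a+2\chi'\partial_ua-2(s-1)\chi'a\big)\,e^{-(s-1)u}/J,\\
b^\flat&=\chi\,(2s-2)^{-K}(\mathcal Da_K)\,e^{-(s-1)u}/J.
\end{align*}

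We use two kinds of beams. The \emph{full beam} $b$ has profile $f$ and $\tau=0$; for it we set $S=1$. The \emph{truncated beam} $b^X$ has profile $f\zeta_X$. Here $\zeta_X$ equals $1$ within distance $3/X$ of $\Lambda$, vanishes beyond distance $4/X$, and satisfies $|\nabla^j\zeta_X|\ll X^j$. We always assume that $(X,\tau)$ is \emph{admissible} for a large parameter $\lambda$, meaning that
\begin{equation}\label{adm}
\lambda^{1/2}\le e^\tau\le X\le\lambda^{3/2},\qquad S:=Xe^{-\tau}\le\lambda^{1/2-\e}.
\end{equation}

For $k\ge1$, $a_k$ is a combination of the $\Delta_v^ma_0$, $1\le m\le k$. The coefficients are $O(e^{-2mu})$, together with all their $u$-derivatives. So for $u\ge\tau$, with hyperbolic derivatives,
\begin{equation}\label{ak}
|\nabla^ja_0|\ll S^j,\qquad |\nabla^ja_k|+|\nabla^j\mathcal Da_{k-1}|\ll S^{j+2k}e^{2(\tau-u)}\quad(k\ge1).
\end{equation}

Capital letters denote sums over $\Gamma$; for example $B=\sum_\gamma b\circ\gamma$. If a function is $O(e^{-\sigma' d(o,x)})$ with $\sigma'>2$, its sum over $\Gamma$ is bounded and integrable on $M$, hence lies in $L^2(M)$. Therefore
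\[
B=L_s^{-1}(B^\sharp+B^\flat)
\]
for $\sigma>2$, and this formula continues $B$ meromorphically to $\sigma>1$. The same holds for $B^X$.

Away from the poles these functions have norms bounded polynomially in $X$ and $|s|$. For $|t|\asymp\lambda$ the bound is $\lambda^{O(1)}$, with an exponent independent of $K$, while $\|B^\flat\|$ and $\|B^{X\flat}\|$ are $O(\lambda^{4-2K\e})$. We call a quantity \emph{negligible} if it is $O(\lambda^{-N})$ for any prescribed $N$, once $K$ is large enough.

The amplitude $a$ depends locally on the profile. So (G1) gives, for each $R'$,
\begin{equation}\label{near}
b=b^X\quad\text{on }\cH_{R'}\cap\{u\ge\log X+O(1)\}.
\end{equation}
Also by (G1), $b^{X\sharp}$ is supported in $\cH_{O(1)}$ when $\tau=\log X$.

For $\beta\ge0$, let $(M_\beta)$ be the following statement. For all data, all small $\e$, all large $K$ and all admissible $(X,\tau)$, we have on the line $\sigma=1+\e$
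\[
\int_{\lambda/2}^{4\lambda}\big(\|B^X\|^2+\lambda^{-2}\|B^{X\sharp}\|^2\big)\,dt\ll\lambda^{1+O(\e)}\big(X^{\delta-2}+\lambda^{\beta/2-1}\big).
\]

\begin{thm}\label{MS}
The statement $(M_{\beta_0})$ holds.
\end{thm}

\subsection{Collisions control the mean square}
For $\gamma\in\Gamma$ with $Z^2\le e^{d(o,\gamma o)}<4Z^2$, put
\[
\cC_\gamma=\Big\{\xi\in\cK_R\cap\gamma\cK_R:\ \dist(\xi,\Lambda)\le RZ^{-2},\ \Big|\frac{\ip\xi{\gamma v}}{\ip\xi v}-1\Big|\le h\Big\}.
\]
Let $Q_R(Z,h)$ be the sum of $|\cC_\gamma|$ over these $\gamma$. Let $(Q_\beta)$ be the statement that, for all $R$ and $\e$, there is $Z_0$ such that, uniformly in $v$,
\[
Q_R(Z,h)\ll hZ^{\beta+\e}\qquad(Z\ge Z_0,\ 0<h\le1/Z).
\]

\begin{prop}\label{QM}
For $0\le\beta\le2$, $(Q_\beta)$ implies $(M_\beta)$.
\end{prop}

\begin{proof}
By (\ref{res}) it suffices to treat $B^{X\sharp}$. Write $b^{X\sharp}=\lambda e^{-\sigma\tau}\alpha_te^{-itu}$. The function $\alpha_t$ is supported in
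\[
\Omega=\{\tau\le u\le\tau+1,\ \xi\in\supp f\zeta_X\},
\]
and $|\nabla^j(\lambda\partial_t)^m\alpha_t|\ll S^j$. Insert a smooth weight in $t\asymp\lambda$ and unfold $\|B^{X\sharp}\|^2$. We get a sum, over $\lambda^{O(1)}$ elements $\gamma$, of integrals over $\Omega\cap\gamma\Omega$ with phase $t\Phi$. Here $\Phi=u-u'$ and $u'=u\circ\gamma^{-1}$.

The Hessian of $u$ is $(J'/J)(\text{metric}-du\otimes du)$, and $J'/J-1=O(e^{-2u})$ with all derivatives. By induction, $|\nabla^j\Phi|\ll|\nabla\Phi|+e^{-2\tau}$. Put $\mu=S\lambda^{-1+\e}$, so that $e^{-2\tau}\le\mu\le\lambda^{-1/2}$. Split the integral with a smooth function of $|\nabla\Phi|^2/\mu^2$. The part where $|\nabla\Phi|\ge\mu$ is negligible by (\ref{NS}). In the other part, integration by parts in $t$ removes the points with $|\Phi|>\lambda^{-1+\e}$.

Let $\Omega_\gamma$ be the set of $x\in\Omega\cap\gamma\Omega$ with $|\nabla\Phi|\le2\mu$ and $|\Phi|\le\lambda^{-1+\e}$. Up to a negligible term,
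\[
\int_{\lambda/2}^{4\lambda}\lambda^{-2}\|B^{X\sharp}\|^2dt\ll\lambda\sum_\gamma e^{-2\tau}\vol(\Omega_\gamma)\ll\lambda\sum_\gamma|\xi(\Omega_\gamma)|.
\]
The finitely many $\gamma$ with $e^{d(o,\gamma o)}\le 4Z_0^2$ contribute $O(\lambda X^{\delta-2})$, by Lemma \ref{area}.

For any other $\gamma$, let $Z$ be the power of $2$ with $Z^2\le e^{d(o,\gamma o)}<4Z^2$, and let $x\in\Omega_\gamma$. The points $o$ and $\gamma o$ are within $O(1)$ of the points reached by going back from $x$ for time $\tau$ along two geodesics which meet at angle $O(\mu)$. Hence
\[
Z\ll\mu e^\tau=X\lambda^{-1+\e}\le\lambda^{1/2+\e}.
\]
In particular $\dist(\xi(x),\Lambda)\le4/X\ll Z^{-2}$. The forward endpoints of the two geodesics are $O(\mu e^{-\tau})$ apart as seen from $\gamma o$, so $\xi(x)\in\gamma\cK_{2R}$.

Finally, put $\eta'=x+\nabla u'$. Then $\ip{\eta(x)}{\eta'}=|\nabla\Phi|^2/2$, and (\ref{eta}) for $\gamma v$ gives $\ip{\eta(x)}{\gamma v}=2e^{u'}(1+O(\mu^2))$. Since $\ip{\eta(x)}v=2e^u$, we conclude that $\xi(x)\in\cC_\gamma$, with a larger $R$ and with $h\asymp\lambda^{-1+\e}$. Apply $(Q_\beta)$ and sum over $Z\ll\lambda^{1/2+\e}$.
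\end{proof}

\subsection{The mean square controls collisions}
For $g\in G$ and $\gamma\in\Gamma$ write $c_\gamma(g)=\ip{g\be}{\gamma v}$. If this is positive, write $z_\gamma(g)=z_{g^{-1}\gamma v}$, as in (\ref{coord}). The next lemma passes from the precision $h$ to the coarser precision $1/Z$.

\begin{lem}\label{coarse}
Given $R$, there is $R'$ with the following property. For $Z$ large, $h\le1/Z$ and $Z^2\le e^{d(o,\gamma o)}<4Z^2$, there is $\cG_\gamma\subset\cG_{R'}(Z)$ with
\[
|\cC_\gamma|\ll\frac hZ\vol(\cG_\gamma),\qquad\vol(\cG_\gamma)\ll\frac1Z.
\]
Every $g\in\cG_\gamma$ satisfies $|\log(c_1(g)/c_\gamma(g))|\le R'/Z$, and for $\gamma'\in\{1,\gamma\}$,
\[
g\infty\in\gamma'\cK_{R'},\qquad Z/R'\le c_{\gamma'}(g)\le R'Z,\qquad|z_{\gamma'}(g)|\le R'.
\]
In particular $(Q_2)$ holds.
\end{lem}

\begin{proof}
Assume $\cC_\gamma\ne\emptyset$, and let $m$ be the midpoint of $[o,\gamma o]$. In this proof, normalize null vectors by $\ip\xi m=1$. Let $\vartheta$ be the angle at $m$ between $\xi$ and $\gamma o$. With $d=d(o,\gamma o)$,
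\[
\ip\xi o=\cosh\tfrac d2+\sinh\tfrac d2\cos\vartheta,\qquad\ip\xi{\gamma o}=\cosh\tfrac d2-\sinh\tfrac d2\cos\vartheta.
\]
On $\cC_\gamma$ we have $\ip\xi o\asymp\ip\xi v\asymp\ip\xi{\gamma v}\asymp\ip\xi{\gamma o}$. So there $\sin\vartheta\gg1$, and all four numbers are $\asymp Z$. Near $\cC_\gamma$, the visual metrics from $o$ and $\gamma o$ are thus comparable to $Z^{-1}$ times the visual metric from $m$.

Decompose $v$ and $\gamma v$ into multiples of the two null vectors of the geodesic $(o,\gamma o)$ and a bounded orthogonal part. This gives
\[
\ip\xi v=A(1+\cos\vartheta)+O(1),\qquad\ip\xi{\gamma v}=A'(1-\cos\vartheta)+O(1),
\]
where the errors are bounded in $C^2$ on the visual sphere of $m$. Evaluating at a point of $\cC_\gamma$ shows that $A,A'\asymp Z$. Hence $\ell=\ip\xi{\gamma v-v}/Z$ is bounded in $C^2$, has gradient $\gg1$ near $\cC_\gamma$, and is $O(h)$ on $\cC_\gamma$.

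On the visual sphere of $m$, let $\mathcal N$ be the $1/Z$-neighborhood of $\cC_\gamma$. A disc of radius $1/Z$ meets $\cC_\gamma$ in area $O(h/Z)$. Covering $\cC_\gamma$ by such discs with separated centers gives $\operatorname{area}(\cC_\gamma)\ll hZ\operatorname{area}(\mathcal N)$. Moreover $\ell=O(1/Z)$ on $\mathcal N$, so $\operatorname{area}(\mathcal N)\ll1/Z$.

Take $\cG_\gamma=\{g:d(go,m)\le1,\ g\infty\in\mathcal N\}$. Its Haar measure is comparable to $\operatorname{area}(\mathcal N)$, which gives the two inequalities. The point $m$ lies in $\cH_{O(1)}$, and as seen from $m$ the set $\mathcal N$ is within $O(1/Z)$ of $\Lambda$. So $\cG_\gamma\subset\cG_{R'}(Z)$ by (G1). The bound on $z_{\gamma'}$ follows from (\ref{coord}) at $x=o$, and the other properties were shown above. By (G3), $Q_R(Z,h)\ll hZ^{2\delta-2}$.
\end{proof}

\begin{prop}\label{MQ}
For $\beta_0\le\beta\le2$, $(M_\beta)$ implies $(Q_{\beta'})$ with $\beta'=\max\{\beta_0,\beta/2\}$.
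\end{prop}

\begin{proof}
\textbf{Step 1: a Dirichlet polynomial.} Let $R'$ be as in Lemma \ref{coarse}, and put $\cG=\cG_{R'}(Z)$. Take a datum $(v,f)$ with $f=1$ on $\cK_{R'}$ and $\supp f\subset\cK_{2R'}$. Take non-negative $F\in C_c^\infty(\mathbb C)$ and $\psi\in C_c^\infty(\mathbb R)$, equal to $1$ on a large disc and a large interval about $0$. Define
\[
p_\gamma(g)=\frac Z{c_\gamma}f(\gamma^{-1}g\infty)F(z_\gamma)\int_0^\infty\psi\Big(\log\frac{c_\gamma y}{2Z}\Big)\psi(\log y)\frac{dy}{y^2}
\]
if $c_\gamma=c_\gamma(g)>0$, and $p_\gamma(g)=0$ otherwise. Put
\[
P(t,g)=\sum_\gamma p_\gamma(g)(c_\gamma/2)^{-it}.
\]
The weights are bounded and non-negative, and they vanish unless $d(go,\gamma o)\le\log Z+O(1)$. So $P\ll n(g)$, where $n=n_{R''}$ for a suitable $R''$. On $\cG_\gamma$ we have $p_1p_\gamma\gg1$. Also $p_\gamma(g)=p_1(\gamma^{-1}g)$. Lemma \ref{coarse}, folding over $\Gamma$, and the positivity of the Fej\'er kernel now give
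\begin{align}
Q_R(Z,h)&\ll\frac hZ\int_{\Gamma\backslash\cG}\ \sum_{|\log(c_\gamma/c_{\gamma'})|\le R'/Z}p_\gamma(g)p_{\gamma'}(g)\,dg\nonumber\\
&\ll\frac h{Z^2}\int_0^Z\int_{\Gamma\backslash\cG}|P(t,g)|^2\,dg\,dt.\label{fejer}
\end{align}
By Lemma \ref{area}, the range $t\le Z^\e$ contributes $O(hZ^{\beta_0+2\e})$. From now on let $t\in[\lambda,2\lambda]$ with $Z^\e\le\lambda\le Z$.

\textbf{Step 2: a pulse at time $\log Z$.} Use the truncated beam with $X=\lambda^{3/2-2\e}$ and $e^\tau=\lambda^{1-\e}$, so $S=\lambda^{1/2-\e}$. Put $\hat\psi(s)=\int\psi(u)e^{su}du$ and
\[
w_t=\frac1{2\pi i}\int_{\operatorname{Re}s=3}b^X\,\Big(\frac{s-1}{it}\Big)^KZ^{s-1-it}\,\hat\psi(s-1-it)\,ds.
\]
By Laplace inversion $w_t=\alpha\,e^{-itu}/J$, where
\[
\alpha=\sum_{k=0}^K(2it)^{-k}a_k\,\Big(1-\frac{\partial_u}{it}\Big)^{K-k}\psi(u-\log Z).
\]
The factor $\chi(u-\tau)$ has disappeared because it equals $1$ on the support of $\alpha$.

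Sum over $\Gamma$ to get $W_t$, and move the contour to $\operatorname{Re}s=1+\e$. By the decay of $\hat\psi$, the residues are negligible, and so is the part of the line with $\operatorname{Im}s\notin[\lambda/2,4\lambda]$. On the rest, the multiplier of $B^X$ is $O(Z^\e(1+|\operatorname{Im}s-t|)^{-2})$. Young's inequality and $(M_\beta)$ give
\begin{equation}\label{pulse}
\int_\lambda^{2\lambda}\|W_t\|^2dt\ll Z^{O(\e)}\big(\lambda^{3\delta/2-2}+\lambda^{\beta/2}\big)\ll Z^{\beta/2+O(\e)}.
\end{equation}

\textbf{Step 3: recovering $P$ from the pulse.} Put $k_t=F(z)\psi(\log y)y^{it}$. We claim that for $g\in\cG$,
\begin{equation}\label{recover}
P(t,g)=\frac{itZ}{2\pi}\int_{\bH}W_t(gx)k_t(x)\,dx+O\Big(\frac{n(g)}t\Big).
\end{equation}
At most $n(g)$ of the terms $w_t(\gamma^{-1}gx)$ of $W_t(gx)$ meet $\supp k_t$. Fix one, and view $u$, $\xi$, $\alpha$ as functions of $x$ through $\gamma^{-1}g$. They belong to the vector $v'=g^{-1}\gamma v$, which has size $O(Z)$. The phase of the integral is $-t\Phi$, with $\Phi=u-\log y$.

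By (\ref{eta}) we have $\ip{x+\nabla u}{v'}=2e^u\asymp Z$ on the support, whereas $\ip{x+\nabla\log y}{v'}=c_\gamma y$. So if $c_\gamma/Z$ is less than a small positive constant, then $|\nabla\Phi|\gg1$. In that case the term is negligible by (\ref{NS}), and $p_\gamma(g)=0$.

Otherwise $c_\gamma\asymp Z$, and $z_\gamma=O(1)$ by (\ref{coord}). Fix $y$. By (\ref{coord}), $\Phi$ is a radial function of $z-z_\gamma$, with $|\nabla_z\Phi|\asymp|z-z_\gamma|$. At $z_\gamma$ its value is $\log(c_\gamma/2)$, its Hessian is $c_\gamma/(yJ)$ times the identity, and $\xi$ takes the value $\xi^*=\gamma^{-1}g\infty$.

Let $\alpha^0$ be defined like $\alpha$, with $f$ in place of $f\zeta_X$. We show that $\alpha=\alpha^0$ where $|z-z_\gamma|$ is less than a small multiple of $1/S$. Consider such a point with $\xi\in\supp f$. Then $\dist(\xi,\xi^*)\le1/X$, because $SZ\ge X$, and so $\xi^*\in\cK_{4R'}$. Since $g\in\cG$, the point $\gamma^{-1}g(z_\gamma,Z)$ lies in $\cH_{O(1)}$. It has endpoint $\xi^*$ and $u=2\log Z+O(1)$. By (G1), $\dist(\xi^*,\Lambda)\ll Z^{-2}$, which is $o(1/X)$. Hence $\zeta_X=1$ near $\xi$, as required.

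By (\ref{NS}) with $\mu\asymp1/S$, the contribution of $\alpha-\alpha^0$ is negligible. Further, $\alpha^0=f\,\psi(u-\log Z)+O(1/t)$, with all derivatives. Stationary phase in $z$, followed by integration in $y$, evaluates the term as
\[
\frac{2\pi}{itZ}\Big(p_\gamma(g)(c_\gamma/2)^{-it}+O(1/t)\Big).
\]
This proves (\ref{recover}).

\textbf{Step 4.} Combining (\ref{recover}) with Lemmas \ref{test} and \ref{area} and with (\ref{pulse}),
\[
\int_\lambda^{2\lambda}\int_{\Gamma\backslash\cG}|P|^2\ll Z^2\int_\lambda^{2\lambda}\|W_t\|^2dt+Z^{2+\beta_0}\log Z\ll Z^{2+\beta'+O(\e)}.
\]
Sum over dyadic $\lambda$ and insert the result in (\ref{fejer}).
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{MS}]
Start from $(Q_2)$, and apply Propositions \ref{QM} and \ref{MQ} alternately. After $k$ rounds we have $(Q_\beta)$ with $\beta=\max\{\beta_0,2^{1-k}\}$. As $k$ is arbitrary, $(Q_{\beta_0})$ holds, and hence so does $(M_{\beta_0})$.
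\end{proof}

\section{Effective orbit counting}

Let $(v_1,f_1)$ and $(v_2,f_2)$ be data with $v_1$ null, and let $(u_i,\xi_i)$ be their coordinates. Put $m_\gamma=f_1(\xi_1(\gamma o))$ if $u_1(\gamma o)\ge0$, and $m_\gamma=0$ otherwise. In this section we write
\[
c_\gamma=\tfrac12\ip{v_1}{\gamma v_2},\qquad w_\gamma=m_\gamma f_2(\gamma^{-1}v_1),\qquad N(T)=\sum_{c_\gamma<T}w_\gamma.
\]
If $w_\gamma\ne0$, then $c_\gamma\asymp\ip{v_1}{\gamma o}\asymp e^{d(o,\gamma o)}$.

\begin{thm}\label{orbit}
There are constants $A_j=O(1)$ such that, for $T\ge1$ and uniformly in the data,
\[
N(T)=\sum_jA_jT^{s_j}+O\big(T^{\max\{1,3\delta/4\}+\e}\big).
\]
\end{thm}

\subsection{The Dirichlet series as a pairing of beams}
Let $\mathcal Z(s)=\sum w_\gamma c_\gamma^{-s}$. Let $b_1,b_2$ be the full beams, for any $K\ge0$, and let $(\cdot,\cdot)$ be the bilinear pairing on $L^2(M)$. Put $\sigma_1=\delta/2+\e$.

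\begin{lem}\label{pair}
The function $\mathcal Z$ continues meromorphically to $\sigma>1$, and for $1+\e\le\sigma\le3$,
\begin{gather*}
-2\pi\mathcal Z(s)=(B_1,L_sB_2)-\mathcal E(s),\\
\mathcal E(s)=\sum_\gamma\int A_\gamma(s,x)\,e^{-sU_\gamma(x)}dx,\qquad U_\gamma(x)=u_1(x)+u_2(\gamma^{-1}x).
\end{gather*}
Here $A_\gamma$ is a linear combination of $(s-1)^k$, $-2K\le k\le1$. Its coefficients are bounded by a function $M_\gamma(x)$ with
\[
\sum_\gamma\int M_\gamma e^{-\sigma U_\gamma}dx\ll1\qquad(\sigma_1\le\sigma\le3).
\]
\end{lem}

\begin{proof}
Let $\sigma>2$. Then $b_2$ is the convolution of $-L_sb_2$ with the Green function $e^{-(s-1)d}/(4\pi\sinh d)$. Evaluate this identity at a point tending to a null direction $\eta$, and compare leading terms. Since $L_sb_2\ll_s e^{-(\sigma+2)d(o,x)}$, dominated convergence applies, and gives
\[
\int\ip x\eta^{-s}L_sb_2(x)\,dx=-2\pi f_2(\eta)\big(\tfrac12\ip\eta{v_2}\big)^{-s}.
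\]
The right side is $0$ if $f_2(\eta)=0$. Take $\eta=\gamma^{-1}v_1$ and unfold $(B_1,L_sB_2)$. We obtain the stated identity for $\sigma>2$, with
\[
A_\gamma e^{-sU_\gamma}=\big(b_1(x)-m_\gamma e^{-su_1(x)}\big)(L_sb_2)(\gamma^{-1}x).
\]
It remains to bound this integrand; the continuation then follows.

Choose half-space coordinates in which $e^{-u_1}=y$; then $o$ is at bounded distance from $(0,1)$. We have $b_1=\chi(-\log y)(f_1(z)+O(y^2))y^s$. Write $\gamma o=(z_0,y_0)$ and $\rho=d(x,\gamma o)$. On the support of $b_2(\gamma^{-1}x)$ we have $u_2(\gamma^{-1}x)=\rho+O(1)$.

Suppose first that $y_0\le1$ and $z_0$ is within distance $1$ of $\supp f_1$. Then $y_0\asymp e^{-d(o,\gamma o)}$. Since $|z-z_0|+y\ll y_0e^\rho$, on that support we may take $M_\gamma\ll y_0e^\rho\cdot e^{-2\rho}$. The integral of $y^\sigma$ over the sphere of radius $\rho$ about $\gamma o$ is $O(y_0^\sigma(1+\rho)e^{\max\{\sigma,2-\sigma\}\rho})$. As $\sigma>1/2$, this gives $\int M_\gamma e^{-\sigma U_\gamma}\ll y_0^{\sigma+1}$.

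In the remaining case $m_\gamma=0$. On $\supp b_1$ we then have $\rho\ge d(x,o)+d(o,\gamma o)-O(1)$. Taking $M_\gamma\ll e^{-2\rho}$ on the common support gives $\int M_\gamma e^{-\sigma U_\gamma}\ll e^{-(\sigma+2)d(o,\gamma o)}$.

Both bounds are summable over $\gamma$ by (G3), because $\sigma_1+1>\delta$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{orbit}]
\textbf{Step 1: smoothing.} Take a smooth $k\ge0$, supported in $[0,1]$ and of integral $1$, and let $\lambda_1=T^{\delta/4-\e}$. Put
\[
\tilde N(T')=\int N(T'e^{r/\lambda_1})k(r)\,dr,\qquad \hat k(s)=\int k(r)e^{sr}dr.
\]
Then $\tilde N(Te^{-1/\lambda_1})\le N(T)\le\tilde N(T)$, and
\[
\tilde N(T')=\frac1{2\pi i}\int_{\operatorname{Re}s=3}\mathcal Z(s)\,\hat k(s/\lambda_1)\,T'^s\,\frac{ds}s.
\]
The two values of $T'$ are treated alike, so take $T'=T$.

Move the contour to $\sigma=1+\e$, using Lemma \ref{pair} with $K=0$. The residues give $\sum A_jT^{s_j}+O(T^\delta/\lambda_1)$, where $A_j=s_j^{-1}\operatorname{Res}_{s_j}\mathcal Z$. On the new line $\mathcal Z\ll1+|t|$, by (\ref{res}). So the ranges $|t|\ll T^\e$ and $|t|\gg T^{\delta/4}$ contribute $O(T^{1+2\e})$. By a smooth dyadic partition and complex conjugation, it remains to bound
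\[
I=\int\mathcal Z(\sigma+it)\,T^{\sigma+it}\,V(t)\,dt,\qquad T^\e\le\lambda\le T^{\delta/4},
\]
where $\supp V\subset[\lambda/2,4\lambda]$ and $V^{(j)}\ll\lambda^{-1-j}$.

\textbf{Step 2: short paths do not contribute.} Use Lemma \ref{pair} with $K$ large. Integration by parts in $t$ shows that
\begin{equation}\label{short}
\int(s-1)^k\,(Te^{-U})^{it}\,V(t)\,dt\ll_{k,N}\lambda^{-N}\qquad\text{if }U\le\log T-1.
\end{equation}
So the part of $\mathcal E$ with $U_\gamma\le\log T-1$ is negligible in $I$. On the other part, $T^\sigma e^{-\sigma U_\gamma}\ll T^{\sigma_1}e^{-\sigma_1U_\gamma}$. Thus $\mathcal E$ contributes $O(\lambda T^{\sigma_1})=O(T^{3\delta/4+\e})$.

\textbf{Step 3: truncating both beams.} Let $X=e^\tau=\min\{\lambda^{3/2},T^{1/2-\e}\}$, which is admissible. Write $\approx$ for equality up to terms which are negligible in $I$. We claim that
\begin{align*}
(B_1,L_sB_2)&\approx(B_1,B_2^\sharp)\approx(B_1^X,B_2^\sharp)\approx(B_1^X,L_sB_2)\\
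&=(L_sB_1^X,B_2)\approx(B_1^{X\sharp},B_2)\approx(B_1^{X\sharp},B_2^X).
\end{align*}
The equality is the symmetry of $L_s$. Three of the other steps only add or drop a $\flat$-term.

The remaining two steps replace a full beam by its truncation. In both, the other factor is supported in some $\cH_{R'}$. On that set, by (\ref{near}) and analytic continuation, $B_i-B_i^X$ is the locally finite sum of the translates of $b_i-b_i^X$, and only points with $u_i\le\log X+O(1)$ occur. So the difference of the two pairings is an integral of terms $(s-1)^ke^{-sU}$, of total mass $T^{O_K(1)}$, with
\[
U\le2\log X+O(1)\le\log T-1.
\]
It is negligible by (\ref{short}), which proves the claim.

By Cauchy--Schwarz and Theorem \ref{MS}, the last pairing contributes
\[
\ll T^{1+O(\e)}\big(\lambda X^{\delta-2}+\lambda^{\beta_0/2}\big)\ll T^{O(\e)}\big(\lambda T^{\delta/2}+T\lambda^{\beta_0/2}\big).
\]
Since $\lambda\le T^{\delta/4}\le T^{1/2}$ and $1+\beta_0/4=\max\{1,3\delta/4\}$, the theorem follows after renaming $\e$.
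\end{proof}

\section{Effective counting for general circle packings}

We now assume the hypotheses of Theorem \ref{main}. Local finiteness of $\cP$ is equivalent to that of the planes $\hat C$ in $\bH$, so it is invariant under $G$. Put $\rho_C=d(o,\hat C)$.

Choose $R_0$ so that $\cH_{R_0}$ contains $o$ and meets every plane $\hat C$. Put $\cH'=\cH_{R_0+1}$ and $\cH''=\cH_{R_0+2}$. In a right triangle, the vertex of the right angle is within $\log(1+\sqrt2)<0.9$ of the hypotenuse. Hence the perpendicular from $o$ to $\hat C$ lies in $\cH_{R_0+0.9}$.

Over any fixed bounded region of $\mathbb C$, comparison with geodesics to $o$ gives a constant $y_*>0$ with the following properties.
\begin{enumerate}
\item[(V)] The top of each hemisphere $\hat C$ of radius at most $y_*$ lies in $\cH'$. The vertical segment from any point of $\cH'$ up to height $y_*$ lies in $\cH''$.
\end{enumerate}

\subsection{Reformulation into orbit counting problems}
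\begin{lem}\label{cusp}
After shrinking the horoballs, $\hat C\cap H_p\ne\emptyset$ implies $p\in C$. For each parabolic point $p$ we have $\sum_{C\ni p}e^{-\sigma\rho_C}<\infty$ when $\sigma>1$. If $p\neq\infty$, then $O_p(T)$ circles through $p$ have curvature less than $T$.
\end{lem}

\begin{proof}
Move $p$ to $\infty$. Each plane $\hat C$ passes within bounded distance of $\Gamma o$. The points of $\Gamma o$ have bounded height and lie above a bounded neighborhood of $\Lambda\cap\mathbb C$, on which the stabilizer $\Gamma_p$ acts cocompactly. So each $C$ has a $\Gamma_p$-translate meeting a fixed compact set.

By local finiteness, the lines and the circles of radius at least $1$ form finitely many $\Gamma_p$-orbits. In particular the finite radii are bounded, which is the first claim.

The translations have finite index in $\Gamma_p$. The orbit of a line under them is locally finite, so it is a single line or an equally spaced parallel family. For a line $C$, both $\sinh\rho_C$ and the curvature in the original coordinates are proportional to the Euclidean distance of $C$ from a fixed point. The other two claims follow.
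\end{proof}

Fix such horoballs, and fix $R_1$ with $\cH''\setminus\bigcup H_p\subset\Gamma B(o,R_1)$. Then:
\begin{enumerate}
\item[(H)] A segment in $\cH''$ which avoids $\Gamma B(o,R_1)$ lies in a single horoball.
\end{enumerate}

For $\xi\notin C$, let $r(C,\xi)$ be the ray to $\xi$ which starts perpendicularly from $\hat C$. We attach each such ray to the first orbit points that it passes. Put $v_C=2e^{-\rho_C}n_C$, which is a bounded vector.

\begin{lem}\label{part}
There are smooth functions $\varphi_C\ge0$ on $\partial\bH$, for $C\in\cP$, with uniformly bounded derivatives, supported in $\{|\ip\xi{v_C}|\gg1\}$, and with the following properties.
\begin{enumerate}
\item If $\varphi_C(\xi)\ne0$, then $r(C,\xi)$ passes within $O(1)$ of $o$.
\item $\sum_\gamma\varphi_{\gamma^{-1}C}(\gamma^{-1}\xi)\le1$. If $r(C,\xi)$ meets $B(\gamma'o,R_1)$ for some $\gamma'\in\Gamma$, then the sum equals $1$, and only those $\gamma$ with $d(\gamma o,\hat C)\le d(\gamma'o,\hat C)$ contribute.
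\item The family $\cP_0=\{C:\varphi_C\not\equiv0\}$ satisfies $\sum_{C\in\cP_0}e^{-\sigma\rho_C}<\infty$ for $\sigma>1$.
\end{enumerate}
\end{lem}

\begin{proof}
By (\ref{eta}), $r(C,\xi)$ passes within $O(1)$ of $o$ if and only if $|\ip\xi{v_C}|\gg1$. So there is a fixed smooth function $\psi\geq0$, vanishing near $0$, such that $\psi_C(\xi)=\psi(|\ip\xi{v_C}|)$ equals $1$ whenever the ray meets $B(o,R_1)$.

Let $A_C(\xi)$ be the sum of $\psi_{\gamma^{-1}C}(\gamma^{-1}\xi)$ over the $\gamma$ with $d(\gamma o,\hat C)<\rho_C$. Let $A'_C(\xi)$ be the same sum with $\le$ in place of $<$. Taking the cutoff $\chi$ of Section 3 to be non-decreasing, put
\[
\varphi_C=\psi_C\int_0^1\chi'\big((1-a)A_C+aA'_C\big)\,da.
\]
Group the terms of the sum in (2) by the value of $d(\gamma o,\hat C)$. The sum then telescopes to $\chi\big(\sum_\gamma\psi_{\gamma^{-1}C}(\gamma^{-1}\xi)\big)$. This proves (1) and (2).

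Let $\xi\in\supp\psi_C$. For each $\gamma$ contributing to $A'_C(\xi)$, the ray passes near $\gamma o$ and then near $o$. Hence all derivatives of positive order of $\gamma^{-1}$ at $\xi$ are $O(e^{-d(o,\gamma o)})$. Each unit length of the ray has $O(1)$ such $\gamma$ near it. So the derivatives of $A_C$, $A'_C$ and $\varphi_C$ are uniformly bounded.

For (3), let $\varphi_C(\xi)\ne0$, and let $R_2$ be a large constant. Only finitely many $C$ have $\rho_C\le R_2$. For the others, the initial part of $r(C,\xi)$ of length $\rho_C-R_2$ stays within distance $1$ of the perpendicular from $\hat C$ to $o$, so it lies in $\cH''$. It avoids $\Gamma B(o,R_1)$ by (2). By (H) it lies in one horoball $H_p$, and $H_p$ is within $O(1)$ of $o$. There are finitely many such $p$, and Lemma \ref{cusp} applies.
\end{proof}

\subsection{Decomposition of $E$}
In the rest of the paper write $\gamma o=(z_\gamma,y_\gamma)$, and let $\dist$ denote Euclidean distance in $\mathbb C$. For every $R$ and every $\sigma>q$,
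\begin{equation}\label{bdry}
\sum_{y_\gamma\le R,\ \dist(z_\gamma,\partial E)\le Ry_\gamma}y_\gamma^\sigma<\infty.
\end{equation}
Indeed, $O(y^{-q-\e})$ terms have $y_\gamma\in[y,2y]$. Under (a) this holds because a hyperbolic unit ball contains $O(1)$ orbit points. Under (b) we also use the shadow lemma, $\omega_\Gamma(B(z_\gamma,Ry_\gamma))\asymp y_\gamma^\delta$ for large $R$.

The measure $\omega_\Gamma$ is carried by conical limit points. So (\ref{bdry}) with $\sigma=\delta$, the shadow lemma and Borel--Cantelli give $\omega_\Gamma(\partial E)=0$.

If $\varphi_{C'}(\gamma^{-1}\infty)\ne0$, then $\gamma o$ is within $O(1)$ of the vertical ray above the top of $\gamma\hat C'$. Hence, for a fixed $R_3\ge2e^{R_1}$,
\begin{equation}\label{size}
\gamma C'\subset D_\gamma:=B(z_\gamma,R_3y_\gamma),\qquad\Curv(\gamma C')\asymp e^{\rho_{C'}}/y_\gamma.
\end{equation}
Call $\gamma$ \emph{interior} if the doubled disc $2D_\gamma$ is contained in $E$. List the interior elements as $\gamma_1,\gamma_2,\dots$, with $\gamma_io=(z_i,y_i)$ and $y_1\ge y_2\ge\cdots$.

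Let $0\le\psi_i\le1$ be rescaled copies of one bump function, equal to $1$ on $D_{\gamma_i}$ and supported in $2D_{\gamma_i}$. Put
\[
F_i=\psi_i\prod_{k<i}(1-\psi_k).
\]
A point lies in $O(1)$ of the discs $2D_{\gamma_k}$ of each dyadic size, so $|\nabla^jF_i|\ll y_i^{-j}$. The weight
\[
F(\gamma)=\sum_{i:\ y_i\ge y_\gamma}F_i(z_\gamma)\in[0,1]
\]
equals $1$ for interior $\gamma$. It vanishes unless $z_\gamma\in E$ and $y_\gamma\ll1$.

\begin{lem}\label{cells}
For $\sigma>q$ we have $\sum_{F_i\not\equiv0}y_i^\sigma<\infty$.
\end{lem}

\begin{proof}
Let $d_i=\dist(z_i,\partial E)$, and let $A$ be a large constant. The terms with $d_i\le A^2y_i$ are covered by (\ref{bdry}).

For any other $i$, consider the vertical segment above $z_i$ from height $Ay_i$ to height $d_i/A$. It lies in $\cH''$ by (V). Suppose it met some $B(\gamma o,R_1)$. Then $\gamma$ would be interior, with $y_\gamma>y_i$ and $2D_{\gamma_i}\subset D_\gamma$, and so $F_i\equiv0$. By (H), the segment therefore lies in a horoball $H_p$.

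If $p=\infty$ then $y_i\gg1$, which happens for finitely many $i$. Otherwise let $h_p$ be the Euclidean diameter of $H_p$. Then
\[
y_i\le h_p,\qquad|z_i-p|^2\le Ah_py_i,\qquad\dist(p,\partial E)\ll h_p.
\]
For a given $p$ there are thus $O(h_p/y)$ indices with $y_i\in[y,2y]$. Since $\sigma>1$, they contribute $O(h_p^\sigma)$ in total.

The horoballs which occur and have $h_p\gg1$ meet a fixed compact subset of $\bH$, so there are finitely many. For the others, the top point $(p,h_p)$ lies in $\cH''\setminus\bigcup H_{p'}$, so it is within $R_1$ of an orbit point. Each orbit point serves $O(1)$ horoballs. Hence $\sum h_p^\sigma<\infty$ by (\ref{bdry}).
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{main}]
Put $\sigma=\theta+\e$, with $\e$ so small that no $s_j$ lies in $(\theta,\sigma]$.

\textbf{Step 1:} We show that
\begin{equation}\label{red}
N_T(\cP,E)=\sum_{C'\in\cP_0}\ \sum_{\gamma:\ \Curv(\gamma C')<T}F(\gamma)\,\varphi_{C'}(\gamma^{-1}\infty)+O(T^\sigma).
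\end{equation}
Let $C$ meet $E$. Apart from finitely many exceptions, its radius is less than $y_*$. Consider the vertical segment from the top of $\hat C$ to height $y_*$.

If this segment avoids $\Gamma B(o,R_1)$, then by (V) and (H) it lies in one of finitely many horoballs. By Lemma \ref{cusp}, only $O(T)$ circles of curvature less than $T$ are of this kind.

For every other $C$, Lemma \ref{part}(2) shows that the weights $\varphi_{C'}(\gamma^{-1}\infty)$ with $\gamma C'=C$ add up to $1$, and that only $\gamma$ with $y_\gamma\ll1$ occur. So, up to $O(T)$, $N_T(\cP,E)$ is the double sum in (\ref{red}) restricted to $y_\gamma\ll1$, with $F(\gamma)$ replaced by the indicator of $\gamma C'\cap E\ne\emptyset$.

By (\ref{size}), this indicator equals $F(\gamma)$ unless $2D_\gamma$ meets $\partial E$. The pairs $(\gamma,C')$ where it does have $Ty_\gamma e^{-\rho_{C'}}\gg1$. Their number is thus $\ll\sum(Ty_\gamma e^{-\rho_{C'}})^\sigma$, which is $O(T^\sigma)$ by (\ref{bdry}) and Lemma \ref{part}(3).

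\textbf{Step 2:} Expand $F(\gamma)$. For each $i$ with $F_i\not\equiv0$, each $C'\in\cP_0$ and each sign, take
\begin{gather*}
v_1=y_i\gamma_i^{-1}\be,\qquad f_1=F_i\circ\gamma_i,\\
v_2=\pm v_{C'},\qquad f_2=\varphi_{C'}\mathbf 1_{\{\ip\xi{v_2}>0\}}.
\end{gather*}
These are data with uniform bounds. For $\gamma=\gamma_i\gamma'$ we have $e^{u_1(\gamma'o)}=y_i/y_\gamma$ and $f_1(\xi_1(\gamma'o))=F_i(z_\gamma)$. When $w_{\gamma'}\ne0$ we also have $c_{\gamma'}=y_ie^{-\rho_{C'}}\Curv(\gamma C')$.

So the double sum in (\ref{red}) is the sum, over all these data, of the counts $N(T')$ of Section 4 at $T'=Ty_ie^{-\rho_{C'}}$. By Theorem \ref{orbit},
\[
N(T')=\sum_{s_j>\theta}A_jT'^{s_j}+O(T'^\sigma).
\]
This remains true for $T'\le1$, because $N(T')$ is then bounded and vanishes for small $T'$. By Lemmas \ref{part}(3) and \ref{cells}, the series $\sum(y_ie^{-\rho_{C'}})^\sigma$ converges. Summing gives
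\[
N_T(\cP,E)=\sum_{s_j>\theta}c_j(E)T^{s_j}+O(T^\sigma).
\]
Finally $\omega_\Gamma(\partial E)=0$. The theorem of Oh and Shah quoted in the introduction, applied to a torsion-free finite index subgroup in $\operatorname{PSL}_2(\mathbb C)$, identifies $c_0(E)$ with $c\,\omega_\Gamma(E)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{apol}]
Let $\Gamma$ be the full symmetry group of $\cP$. It is geometrically finite and acts transitively on $\cP$. Boyd \cite{Boy} proved that $1.3<\delta<1.32$. By \cite[Theorem 1]{KKL}, $\delta(2-\delta)$ is the only discrete Laplace eigenvalue on $\Gamma\backslash\bH$. So Theorem \ref{main} applies with $q=\theta=1$ and with no terms $j\geq1$.

For the last claim, let $D$ be a bounded open disc of the packing. Then $\omega_\Gamma(\overline D)=0$, so $N_T(\cP,\overline D)\ll T^{1+\e}$. The circles tangent to $\partial D$ form a M\"obius image of the Ford circles, so $\gg T$ of them have curvature less than $T$. Their tangency points are distinct.

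Let $T_k$ increase rapidly. Let $E$ be the union of $D$ with the tangency points of those circles whose curvature lies in $\bigcup_k[T_k^{1/2},T_k]$. Then $E$ is connected and $\partial E=\partial D$. We have $N_T(\cP,E)\gg T$ at $T=T_k$, and $N_T(\cP,E)=o(T)$ at $T=T_k^{1/2}$.
\end{proof}

\end{document}
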